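\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathcal H}
\def\cB{\mathcal B}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\diam{\operatorname{diam}}
\def\supp{\operatorname{supp}}

\title[Quasiconformal expansion of arbitrary sets]{Quasiconformal expansion of arbitrary sets, non linear potentials, and removability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every compact set $E\subset\C$ of Hausdorff dimension $d<1$ has a $K$-quasiconformal image of dimension at least
$$\frac{Kd}{1+(K-1)d},$$
and we prove the endpoint version of this estimate for Riesz capacities. For maps preserving the real line the bound is optimal for all $d$ and $K$. This gives the exact form, on the line, of Bishop's theorem on maps which increase dimension. In the plane we find the sharp order of the increase that can be guaranteed when $K\leq2$: it is linear in $K-1$ for $d<1$ and quadratic for $1\leq d<2$. As a consequence, the supremum $d(K)$ of the dimensions of the removable sets for bounded $K$-quasiregular maps satisfies $1/d(K)-1\approx (K-1)^2/K$ for all $K>1$.
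\end{abstract}

\maketitle

\section{Introduction}

An orientation preserving homeomorphism $\phi\in W^{1,2}_{\rm loc}(\C)$ of the plane is $K$-quasiconformal if its Beltrami coefficient $\mu_\phi=\bar\partial\phi/\partial\phi$ satisfies
$$|\mu_\phi|\leq k:=\frac{K-1}{K+1}\quad\mbox{a.e.}$$
Maps on an open set which satisfy the same inequality, but need not be injective, are called $K$-quasiregular. By a theorem of Astala \cite{Ast}, if $E$ is a compact set of Hausdorff dimension $\dim E=d$, then
\begin{equation}\label{astala}
\frac1{\dim\phi(E)}-\frac12\geq\frac1K\Bigl(\frac1d-\frac12\Bigr).
\end{equation}
Equality holds for some specially designed Cantor sets. For lines and their subsets there are better estimates, due to Becker and Pommerenke \cite{BP}, Smirnov \cite{Smi}, and Prause and Smirnov \cite{PS}. See \cite{Tys} for a recent survey.

In the opposite direction, one may ask how much the dimension of an \emph{arbitrary} set can be increased. Bishop \cite{Bis} proved that every compact planar set of positive dimension has quasiconformal images of dimension arbitrarily close to $2$. On the line he obtained quasisymmetric images of dimension arbitrarily close to $1$. These statements do not tell what can be done with a prescribed dilatation. So let us set
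$$\Delta(d,K)=\inf_E\,\sup_\phi\,\dim\phi(E),$$
where $E$ runs over the compact sets of dimension $d$ and $\phi$ over the $K$-quasiconformal maps. We define $\Delta_\R(d,K)$ in the same way, requiring $E\subset\R$ and $\phi(\R)=\R$.

The question is tied to the Painlev\'e problem. A compact set $E$ is $K$-removable if, for each open $\Omega\supset E$, all bounded $K$-quasiregular maps on $\Omega\setminus E$ extend quasiregularly to $\Omega$. Equivalently, all $K$-quasiconformal images of $E$ are removable for bounded analytic functions (see \cite{ACMOU}). For analytic functions, sets of dimension less than $1$ are removable and sets of dimension greater than $1$ are not. For $K>1$, \eqref{astala} shows that sets of dimension less than $2/(K+1)$ are $K$-removable, and the borderline case was studied in \cite{ACMOU} and \cite{TU}. These results concern the dimension below which \emph{all} sets are $K$-removable. The dimension above which \emph{no} set is $K$-removable is
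$$d(K)=\sup\{\dim E:\ E\mbox{ is compact and $K$-removable}\}.$$
To our knowledge, none of $\Delta_\R$, $\Delta$, $d(K)$ has been determined before, even in order of magnitude as $K\to1$.

Our main result computes $\Delta_\R$, and it includes an endpoint estimate for the Riesz capacities $\dot C_{\alpha,p}$. For $0<d\leq1$ we define $d_K$ by
\begin{equation}\label{dK}
\frac1{d_K}-1=\frac1K\Bigl(\frac1d-1\Bigr),\qquad\mbox{that is,}\qquad d_K=\frac{Kd}{1+(K-1)d}.
\end{equation}

\begin{theorem}\label{main}
Let $K>1$ and $0<d<1$, and let $E\subset\C$ be compact.
\begin{itemize}
\item[(a)] Let $1<p,q<\infty$ and $\alpha,\beta>0$ satisfy
$$2-\alpha p=d,\qquad 2-\beta q=d_K,\qquad p-1=\frac{Kd}{d_K}\,(q-1).$$
There is a $K$-quasiconformal map $\phi$ such that, for every disc $B\supset E$,
\begin{equation}\label{capineq}
\frac{\dot C_{\beta,q}(\phi(E))}{\diam(\phi(B))^{d_K}}\geq c(K,d,p)\left(\frac{\dot C_{\alpha,p}(E)}{\diam(B)^d}\right)^{\frac{d_K}{Kd}}.
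\end{equation}
\item[(b)] If $\dim E=d$, there is a $K$-quasiconformal map $\phi$ with $\dim\phi(E)\geq d_K$.
\item[(c)] If $E\subset\R$, the maps in {\rm (a)} and {\rm (b)} can be chosen so that $\phi(\R)=\R$. In this class the value $d_K$ is optimal:
$$\Delta_\R(d,K)=\frac{Kd}{1+(K-1)d}.$$
\end{itemize}
\end{theorem}

Here $\dot C_{\alpha,p}(F)$ is the supremum of $\nu(F)^p$ over the measures $\nu$ on $F$ with $\|\,|x|^{\alpha-2}*\nu\|_{p'}\leq1$, where $p'=p/(p-1)$. We will use it through the Wolff potentials
$$\dot W^\nu_{\alpha,p}(x)=\int_0^\infty\Bigl(\frac{\nu(B(x,r))}{r^{2-\alpha p}}\Bigr)^{p'-1}\frac{dr}r.$$
By Wolff's theorem \cite[Chapter 4]{AH}, if $F$ is compact and $0<\alpha p<2$, then
\begin{equation}\label{wolff}
\dot C_{\alpha,p}(F)\approx\sup\bigl\{\nu(F):\ \supp\nu\subset F,\ \dot W^\nu_{\alpha,p}\leq1\mbox{ on }F\bigr\}.
\end{equation}

Observe that \eqref{dK} is the equality case of \eqref{astala} with $1/2$ replaced by $1$. It was shown in \cite{TU} and \cite{ACTUV} that, if $d_K$ is replaced by the dimension given by equality in \eqref{astala}, the reverse of \eqref{capineq} holds for all $K$-quasiconformal maps, with the same relations among the indices.

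The gain $d_K-d$ vanishes at $d=1$. In the plane there is a second, smaller gain, which persists up to dimension $2$. The next theorem shows that the two together account for all that can be guaranteed.

\begin{theorem}\label{plane}
For $1<K\leq2$ and $0<d<2$,
\begin{equation}\label{order}
\Delta(d,K)-d\approx k\,d\,(1-d)_++k^2\,d\,(2-d),
\end{equation}
with absolute constants. Moreover, $d_K\leq\Delta(d,K)\leq d_K+Ck^2d$ if $d\leq1$.
\end{theorem}

\begin{theorem}\label{remov}
For all $K>1$, with absolute constants,
$$\frac1{d(K)}-1\approx\frac{(K-1)^2}K.$$
In particular, a compact set is $K$-removable for some $K>1$ if and only if its Hausdorff dimension is less than $1$.
\end{theorem}

By comparison, the threshold $d=2/(K+1)$ corresponds to $1/d-1=(K-1)/2$. So the two critical dimensions are comparable for large $K$, but they approach $1$ at different rates as $K\to1$. We do not obtain the exact values of $\Delta(d,K)$ or $d(K)$.

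The paper is organized as follows. In Section \ref{sec2} we construct the maps of Theorem \ref{main}. Section \ref{sec3} deals with the quadratic gain, and Section \ref{sec4} contains the examples which show sharpness. Theorems \ref{plane} and \ref{remov} are proved in Section \ref{sec5}, and Section \ref{sec6} collects some further consequences. We write $A\lesssim B$ if $A\leq CB$ for some constant $C$, and $A\approx B$ if also $B\lesssim A$. Discs are closed, $r(D)$ is the radius of $D$, and $\lambda D$ is the concentric disc of radius $\lambda r(D)$. A map is said to be conformal on a disc if it is so in its interior.

\section{Expansion estimates for non linear potentials}\label{sec2}

\subsection{Strategy for the proof of Theorem \ref{main}}

Let $\nu\neq0$ be a finite measure with compact support. We work with the following regularized version of $\nu(B(x,r))$:
\begin{equation}\label{defm}
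m(x,r)=\sup_{\rho\geq r}\frac r\rho\,\nu(B(x,\rho))=\sup_{\rho>0}\min\Bigl(1,\frac r\rho\Bigr)\,\nu(B(x,\rho)).
\end{equation}
The first supremum is attained, because discs are closed. Also,
\begin{equation}\label{mreg}
\nu(B(x,r))\leq m(x,r)\leq m(x,2r)\leq2m(x,r).
\end{equation}
We will build a map which sends each disc $B(x,r)$ to a set of diameter comparable to $r^{1/K}m(x,r)^{1-1/K}$. Parts (a) and (b) then follow by taking for $\nu$ a measure which is almost extremal for the capacity or the dimension of $E$.

The map is a composition of radial stretchings on disjoint annuli, as in the extremal examples for \eqref{astala}. Since $\nu$ is arbitrary, we have to find the annuli. They come from the ball construction of Jerrard \cite{Jer} and Sandier \cite{San}, with a stronger merging rule.

We will often use the quasisymmetry of $K$-quasiconformal maps \cite[Chapter 3]{AIM}: for distinct $x,y,z\in\C$,
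\begin{equation}\label{qs}
\frac{|\phi(y)-\phi(x)|}{|\phi(z)-\phi(x)|}\leq C(K)\max\bigl(u^K,u^{1/K}\bigr),\qquad u=\frac{|y-x|}{|z-x|}.
\end{equation}
In particular, $\phi(B(x,r))$ contains the disc with center $\phi(x)$ and radius $c(K)\diam\phi(B(x,r))$, and for discs $B'\subset B$,
\begin{equation}\label{qs2}
\Bigl(\frac{r(B')}{r(B)}\Bigr)^{K}\lesssim\frac{\diam\phi(B')}{\diam\phi(B)}\lesssim\Bigl(\frac{r(B')}{r(B)}\Bigr)^{1/K}.
\end{equation}
The mass distribution principle then takes the following form.

\begin{lemma}\label{mass}
Let $\phi$ be quasiconformal, $s>0$, and let $\sigma\neq0$ be a measure on a compact set $F$. If $\sigma(B(x,r))\lesssim\diam(\phi(B(x,r)))^s$ for all $x\in F$ and all $r\leq r_0$, then $\H^s(\phi(F))>0$.
\end{lemma}

\begin{proof}
The measure $\sigma$ has no atoms. Let $U$ be a set of small diameter such that $V=F\cap\phi^{-1}(U)$ has diameter $r>0$. Take $x,y\in V$ with $|x-y|\geq r/2$. By \eqref{qs}, $\diam\phi(B(x,r))\lesssim|\phi(x)-\phi(y)|\leq\diam U$. Hence $\sigma(V)\lesssim(\diam U)^s$.
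\end{proof}

\subsection{Growing families of discs}

\begin{lemma}\label{growth}
Let $\nu\neq0$ be a finite sum of positive point masses. There are times $0=t_0<t_1<\dots<t_N<t_{N+1}=\infty$ and, for each $t\geq0$, a finite family $\cB(t)$ of pairwise disjoint discs of positive mass which cover $\supp\nu$, such that:
\begin{itemize}
\item[(a)] $r(D)=t\,\nu(D)$ for $D\in\cB(t)$. The centers and masses are constant for $t\in[t_j,t_{j+1})$, and there is only one disc for $t\geq t_N$.
\item[(b)] If $0<t\leq t'$ and $D\in\cB(t)$, then $(t'/t)D$ lies in a disc of $\cB(t')$.
\item[(c)] No subfamily of $\cB(t)$ with two or more discs and total mass $M$ is contained in a disc of radius $tM$.
\end{itemize}
If $\supp\nu\subset\R$, all the centers can be taken in $\R$.
\end{lemma}

\begin{proof}
Consider partitions of the atoms into clusters, together with a disc of radius $tM$ containing each cluster of mass $M$. Call such a family reduced if (c) holds, with the masses of the clusters. Two discs which meet lie in a disc whose radius is the sum of their radii. So the discs of a reduced family are disjoint, and each has the mass of its cluster.

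At $t=0$ the atoms themselves form a reduced family. Let $t$ increase, keeping the centers and clusters fixed. The failure of (c) is a closed condition on $t$, and it occurs for large $t$ unless there is only one disc. At the first time $t_1>0$ when it occurs, replace an offending subfamily by a disc of radius $t_1M$ which contains it, and join the corresponding clusters. Repeat until the family is reduced. This defines $\cB(t_1)$, and we continue in the same way. The number of discs drops at each $t_j$, so the process ends with one disc.

Property (b) follows by induction on the number of mergers, because $D\subset D'$ implies $\lambda D\subset\lambda D'$ for $\lambda\geq1$. Finally, a set which is symmetric about $\R$ and lies in $B(c,r)$ also lies in $B(\operatorname{Re}c,r)$.
\end{proof}

\subsection{The main lemma on the size of the image discs}

\begin{lemma}\label{mainlem}
Let $\nu\neq0$ be a finite measure with compact support, let $\tau>0$, and put $K=\max(\tau,1/\tau)$. There is a $K$-quasiconformal map $\phi$ such that
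\begin{equation}\label{size}
\diam\phi(B(x,r))\approx r^\tau\,m(x,r)^{1-\tau}\qquad\mbox{for all }x\in\C,\ r>0,
\end{equation}
with constants depending only on $\tau$. If $\supp\nu\subset\R$, we can take $\phi(\R)=\R$.
\end{lemma}

\begin{proof}
In the first three steps $\nu$ is a finite sum of point masses, and we use the families of Lemma \ref{growth}.

\medskip
\noindent{\it First step: definition of $\phi$.}
Let $j<N$. To each disc $B(c,t_jM)\in\cB(t_j)$, of mass $M$, we associate the enlarged disc $B(c,t_{j+1}M)$. The enlarged discs have disjoint interiors, and each lies in a disc of $\cB(t_{j+1})$. On each of them we set
$$\psi_j(z)=c+(z-c)\Bigl(\frac{\max(|z-c|,\,t_jM)}{t_{j+1}M}\Bigr)^{\tau-1},$$
and we put $\psi_j(z)=z$ elsewhere. For the only disc $B(c,t_NM)$ of $\cB(t_N)$, we set
$$\psi_N(z)=c+(z-c)\Bigl(\frac{\max(|z-c|,\,t_NM)}{M}\Bigr)^{\tau-1},\qquad z\in\C.$$
In all cases $\psi_j(c)=c$. Each $\psi_j$ is $K$-quasiconformal, and for $j<N$ it maps every enlarged disc, and hence every disc of $\cB(t_{j+1})$, onto itself.

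Let $\Phi_j=\psi_N\circ\dots\circ\psi_j$. By downward induction, for $j\geq1$ the map $\Phi_j$ is a homothety of ratio $t_j^{\tau-1}$ on each disc of $\cB(t_j)$. Now $\Phi_j=\Phi_{j+1}$ outside the discs of $\cB(t_{j+1})$, while on each of these discs $\Phi_j$ is $\psi_j$ followed by a homothety. So, again by induction, every $\Phi_j$ is $K$-quasiconformal. We define $\phi=\Phi_0$. If the centers are real, then $\phi(\R)=\R$.

Notice that $\phi$ does not change if we insert in the list $\{t_j\}$ an extra time at which no merger takes place.

\medskip
\noindent{\it Second step: the time at which a given scale is reached.}
Fix $B=B(x,r)$ and put $\Theta=m(x,r)/r$. Let $t_*>0$ be the first time at which some disc of $\cB(t)$ of radius at least $r$ meets $B$. We claim that
\begin{equation}\label{tstar}
\frac1{3\Theta}\leq t_*\leq\frac6\Theta.
\end{equation}
If $D\in\cB(t_*)$ is such a disc, then $D\subset B(x,3r(D))$. Thus $\Theta\geq\nu(D)/(3r(D))=1/(3t_*)$.

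For the other inequality, take $\rho\geq r$ with $\nu(B(x,\rho))=\rho\Theta$, and let $t=3/\Theta$. The discs of $\cB(t)$ which meet $B(x,\rho)$ have a total mass $M$ such that $tM\geq3\rho$. Suppose that all of them have radius less than $\rho$. Then they lie in $B(x,3\rho)$, so by Lemma \ref{growth}(c) there is only one of them. Its radius is $tM\geq3\rho$, a contradiction. Hence some $D\in\cB(t)$ with $r(D)\geq\rho$ meets $B(x,\rho)$, and then $x\in2D$. By Lemma \ref{growth}(b), $t_*\leq2t$.

\medskip
\noindent{\it Third step: proof of \eqref{size}.}
We may assume that $t_*=t_j$ for some $j\geq1$. Write $\phi=\Phi_j\circ\Psi$, where $\Psi=\psi_{j-1}\circ\dots\circ\psi_0$. The map $\Psi$ preserves each of the enlarged discs used to define $\psi_{j-1}$, and it is the identity outside them. By the minimality of $t_*$, those which meet the interior of $B$ have radius at most $r$. Therefore
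$$\Psi(B)\subset3B\qquad\mbox{and}\qquad\Psi^{-1}(B)\subset3B.$$
So $\phi(B)\subset\Phi_j(3B)$ and $\Phi_j(B)\subset\phi(3B)$, and \eqref{qs2} gives $\diam\phi(B)\approx\diam\Phi_j(3B)$.

Some $D\in\cB(t_*)$ with $r(D)\geq r$ meets $B$, so $D\cap3B$ contains a disc $B'$ of radius $r$. On $B'$ the map $\Phi_j$ is a homothety of ratio $t_*^{\tau-1}$. By \eqref{qs2} and \eqref{tstar},
$$\diam\phi(B)\approx\diam\Phi_j(B')=2r\,t_*^{\tau-1}\approx r\,\Theta^{1-\tau},$$
which is \eqref{size}.

\medskip
\noindent{\it Fourth step: general measures.}
Let $\nu_n$ be obtained by moving the mass of each dyadic square of side $2^{-n}$ to a point of $\supp\nu$ in that square. The corresponding function $m_n$ satisfies $m/2\leq m_n\leq2m$ for $r\geq2^{1-n}$. Let $\phi_n$ be the map constructed for $\nu_n$, translated so that $\phi_n(0)=0$. By \eqref{size}, $\diam\phi_n(B(0,1))$ is bounded above and away from zero. So a subsequence converges locally uniformly to a $K$-quasiconformal map \cite[Chapter 3]{AIM}. The estimate \eqref{size} passes to the limit, and so does the invariance of $\R$.
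\end{proof}

\subsection{Proof of Theorem \ref{main} (a)}

Put $\tau=1/K$ and $\lambda=d_K/(Kd)$. By \eqref{dK} and the relations among the indices,
\begin{equation}\label{lambda}
\lambda=1-(1-\tau)d_K,\qquad \lambda\,(q'-1)=p'-1.
\end{equation}
We may assume that $\dot C_{\alpha,p}(E)>0$. By \eqref{wolff} there is a measure $\nu$ on $E$ with $\nu(E)\approx\dot C_{\alpha,p}(E)$ and $\dot W^\nu_{\alpha,p}\leq1$ on $E$. Let $\phi$ be the map of Lemma \ref{mainlem}, and let $\sigma$ be the image of $\nu$ under $\phi$.

To estimate the Wolff potential of $\sigma$ we use a device from \cite[Section 2]{TU}: we pass to a regularized mass, whose Wolff sum is no larger up to a constant, and we match the dyadic scales on the two sides of $\phi$. Fix $x\in E$ and set
$$m_j=m(x,2^j),\qquad f_j=2^{j\tau}m_j^{1-\tau},\qquad \theta_j=2^{-jd}\,\nu(B(x,2^j)).$$
By \eqref{mreg}, $2^\tau\leq f_{j+1}/f_j\leq2$. By \eqref{size}, $\phi(B(x,2^j))$ contains $B(\phi(x),cf_j)$, which therefore has $\sigma$-measure at most $m_j$. Using \eqref{lambda}, we get
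$$\dot W^\sigma_{\beta,q}(\phi(x))\lesssim\sum_{j\in\mathbb Z}\Bigl(\frac{m_j}{f_j^{d_K}}\Bigr)^{q'-1}=\sum_{j\in\mathbb Z}\Bigl(\frac{m_j}{2^{jd}}\Bigr)^{p'-1}.$$
From \eqref{defm}, $2^{-jd}m_j\leq2\sup_{i\geq j}2^{(j-i)(1-d)}\theta_i$. Since $d<1$, it follows that
$$\dot W^\sigma_{\beta,q}(\phi(x))\lesssim\sum_i\theta_i^{p'-1}\sum_{j\leq i}2^{(j-i)(1-d)(p'-1)}\lesssim\dot W^\nu_{\alpha,p}(x)\leq1.$$
Hence $\dot C_{\beta,q}(\phi(E))\gtrsim\nu(E)$, by \eqref{wolff}.

If $E\subset B=B(y,R)$, then $m(y,R)=\nu(E)$, so that $\diam\phi(B)\approx R^\tau\nu(E)^{1-\tau}$. Thus
$$\frac{\dot C_{\beta,q}(\phi(E))}{\diam(\phi(B))^{d_K}}\gtrsim\frac{\nu(E)^{1-(1-\tau)d_K}}{R^{\tau d_K}}=\Bigl(\frac{\nu(E)}{R^d}\Bigr)^\lambda,$$
which is \eqref{capineq}. \qed

\subsection{Proof of Theorem \ref{main} (b)}

Let $0<s_j<d$ with $s_j\to d$. By Frostman's lemma \cite[Chapter 8]{Mat}, there are probability measures $\nu_j$ on $E$ with $\nu_j(B(x,r))\leq C_jr^{s_j}$. Apply Lemma \ref{mainlem} to $\nu=\sum_{j\geq1}2^{-j}\nu_j$, with $\tau=1/K$. For any disc $B$ of radius $r$, with constants depending on $j$,
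$$\diam\phi(B)\gtrsim r^\tau\nu_j(B)^{1-\tau}\gtrsim\nu_j(B)^{1+\tau(1/s_j-1)}=\nu_j(B)^{1/(s_j)_K}.$$
By Lemma \ref{mass}, $\dim\phi(E)\geq(s_j)_K$ for all $j$. Now let $j\to\infty$. \qed

\medskip
If $E\subset\R$, the measures used in (a) and (b) are supported on $\R$, and we can take $\phi(\R)=\R$. This proves (c), except for the inequality $\Delta_\R(d,K)\leq d_K$, which is contained in Lemma \ref{example}.

\section{A random construction for the quadratic gain}\label{sec3}

This section is devoted to the following result.

\begin{proposition}\label{second}
Let $1/4\leq d<2$ and $1<K\leq2$. If $E$ is compact and $\dim E>d$, there is a $K$-quasiconformal map $\phi$ such that
$$\dim\phi(E)\geq d+c\,k^2(2-d),$$
where $c>0$ is an absolute constant.
\end{proposition}

\subsection{Strategy for the proof}

A connected set cannot be separated by annuli, so we argue differently. We put independent random Beltrami coefficients in holes near the set. At a given point, each nearby hole of the right size multiplies the expected value of $|\phi'|^d$ by at least $1+ck^2$. A stopping time argument provides many disjoint holes whenever the set occupies a small fraction of the area. Averaging over random maps is a known way to produce large integral means; see \cite{BS}, for instance. Afterwards we iterate on a Cantor subset of $E$. Passing to such a subset is also a step in \cite{Bis}.

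Recall that for a compactly supported $\mu$ with $\|\mu\|_\infty<1$, the principal solution is the quasiconformal map with Beltrami coefficient $\mu$ which equals $z+O(1/z)$ near infinity. It depends holomorphically on $\mu$, and its derivative with respect to $\mu$ at $\mu=0$ is the Cauchy transform $\frac1\pi\int\frac{\mu(w)}{z-w}\,dA(w)$. See \cite[Chapter 5]{AIM}.

\subsection{The estimate for finitely many discs}

\begin{lemma}\label{block}
There are absolute constants $\kappa_0,c_0\in(0,1)$ and $C_0\geq1$ with the following property. Let $0<\kappa\leq\kappa_0$, $1/4\leq d\leq2$, $0<\rho\leq1/2$, and $z_1,\dots,z_N\in B(0,1)$. Put $\eta=c_0\kappa^2$. Then there is a quasiconformal map $\psi$ with $\|\mu_\psi\|_\infty\leq C_0\kappa$, which is the identity outside $B(0,10)$, is conformal on each $B(z_i,\rho)$, and satisfies
\begin{equation}\label{gain}
\frac1N\sum_{i=1}^N|\psi'(z_i)|^d\geq C_0^{-1}(N\rho^2)^{-\eta}.
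\end{equation}
\end{lemma}

\begin{proof}
Let $A\geq16$ be a large absolute constant to be fixed below, and let $L=8A^2$.

\medskip
\noindent{\it First step: the holes.}
We use the dyadic subsquares of $P_0=[-4,4]^2$. Let $G$ be the union of those with side length in $(\rho/2,\rho]$ which meet $\bigcup_iB(z_i,\rho)$. Then $a:=|G|/|P_0|$ satisfies $a<1$ and $a\lesssim N\rho^2$. Let $n\geq0$ be the largest integer such that $L^na<1$.

For $1\leq j\leq n$, let $\cP_j$ be the finite family of maximal dyadic squares $P$ with $|G\cap P|>L^{-j}|P|$. Let $U_j$ be their union, and put $U_0=G$. Then $U_0\subset U_1\subset\dots\subset U_n$. Since $P_0\notin\cP_j$, maximality gives $|G\cap P|\leq4L^{-j}|P|$ for $P\in\cP_j$. Therefore
$$|P\cap U_{j-1}|\leq L^{j-1}|G\cap P|\leq\frac4L\,|P|.$$
In each $P\in\cP_j$, of side length $\ell(P)$, take two squares $T$ of side $\ell(P)/A$ at opposite corners, and set $F_T=T\setminus U_{j-1}$. Then $|F_T|\geq|T|/2$. Up to null sets, the sets $F_T$ are pairwise disjoint and disjoint from $G$.

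For each $i$ and $j$, the point $z_i$ lies in some $P\in\cP_j$, and it is at distance at least $\ell(P)/2$ from one of the two corner squares of $P$. Choosing one such square for each $j$, we obtain $n$ squares, which we call \emph{good} for $z_i$.

\medskip
\noindent{\it Second step: the effect of one hole.}
For $\lambda=(\lambda_T)$ with $\|\lambda\|:=\max_T|\lambda_T|<1$, let $\phi_\lambda$ be the principal solution for $\mu=\sum_T\lambda_T\chi_{F_T}$. It is conformal on each $B(z_i,\rho)$, so $u(\lambda)=\log\phi_\lambda'(z_i)$ is a holomorphic function of $\lambda$, with $u(0)=0$. Let $T\subset P$ be good for $z_i$, and put $v=\partial u/\partial\lambda_T$. We claim that
\begin{equation}\label{vlow}
|v(\lambda)|\geq c_1\qquad\mbox{for }\|\lambda\|\leq\kappa_0,
\end{equation}
with $c_1,\kappa_0>0$ absolute. First,
$$|v(0)|=\frac1\pi\left|\int_{F_T}\frac{dA(w)}{(z_i-w)^2}\right|\gtrsim\frac{|F_T|}{\ell(P)^2}\gtrsim A^{-2},$$
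because the argument of the integrand varies by less than $1$ on $T$.

Next, suppose that $\lambda$ and $\tilde\lambda$ have norm at most $1/2$ and differ only in the coordinate $T$. Then $\phi_\lambda=g\circ\phi_{\tilde\lambda}$, where $g$ is conformal outside $\phi_{\tilde\lambda}(T)$ and $g(w)=w+O(1/w)$ at infinity. The map $\phi_{\tilde\lambda}$ is $3$-quasiconformal. So by \eqref{qs} we can fix $A$ such that $\phi_{\tilde\lambda}(T)$ always lies in a disc $D$ with $\phi_{\tilde\lambda}(z_i)\notin2D$. By the distortion theorem for univalent functions outside a disc, $3/4\leq|g'|\leq4/3$ outside $2D$. Thus $\operatorname{Re}u$, as a harmonic function of $\lambda_T$ in $|\lambda_T|\leq1/2$, has oscillation at most $\log(4/3)$. Hence $|v(\lambda)|\leq C$ for $\|\lambda\|\leq1/4$. The Schwarz lemma, on complex lines through the origin, gives $|v(\lambda)-v(0)|\leq8C\|\lambda\|$ there, and \eqref{vlow} follows.

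\medskip
\noindent{\it Third step: averaging.}
Let the $\lambda_T$ be independent and uniformly distributed on the circle of radius $\kappa$. The function $h=e^{du/2}$ is holomorphic, and $|h|^2=|\phi_\lambda'(z_i)|^d$. Fix all the coordinates except $\lambda_T$. By Parseval's identity, the mean of $|h|^2$ with respect to $\lambda_T$ is at least the value of
$$|h|^2\Bigl(1+\frac{\kappa^2d^2}4\Bigl|\frac{\partial u}{\partial\lambda_T}\Bigr|^2\Bigr)$$
at $\lambda_T=0$. The factor in parentheses is always at least $1$. If $T$ is good, by \eqref{vlow} it is at least $1+c_1^2\kappa^2/64\geq L^\eta$, provided $c_0$ is small enough. Setting the coordinates equal to zero one after another, and using $L^{n+1}a\geq1$, we obtain
$$\mathbb E\,|\phi_\lambda'(z_i)|^d\geq L^{\eta n}\geq(La)^{-\eta}\gtrsim(N\rho^2)^{-\eta}.$$
This holds for every $i$. So some $\phi=\phi_\lambda$ with $\|\lambda\|\leq\kappa$ satisfies \eqref{gain}.

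\medskip
\noindent{\it Fourth step: localization.}
All the maps $\phi_\lambda$ are conformal in $|z|>6$. By the area theorem, $|\phi_\lambda(z)-z|\leq C$ for $|z|\geq7$ and $\|\lambda\|<1$. By the Schwarz lemma in $\lambda$ and Cauchy's estimate, $|\phi(z)-z|+|\phi'(z)-1|\lesssim\kappa$ for $|z|\geq8$. Fix a smooth function $\chi$ which equals $1$ on $B(0,8)$ and vanishes outside $B(0,9)$, and set
$$\psi(z)=z+\chi(z)\,(\phi(z)-z).$$
If $\kappa_0$ is small, then $|\bar\partial\psi|\leq C_0\kappa|\partial\psi|$ with $C_0\kappa<1$. So $\psi$ is quasiregular. Being the identity near infinity, it has degree one, and thus it is a homeomorphism. It coincides with $\phi$ on $B(0,8)$.
\end{proof}

\subsection{Proof of Proposition \ref{second}}

Take $\kappa=\kappa_0k/C_0$, so that $C_0\kappa\leq k$ and $\eta=c_0\kappa^2\approx k^2$. After a similarity, $E\subset R_0:=[0,1)^2$. Let $\nu$ be a probability measure on $E$ with $\nu(B(x,r))\lesssim r^d$. Let $\delta=2^{-s}$, where $s\geq6$ is a large integer to be chosen. Below, $C$ denotes absolute constants, while the constants in $\lesssim$ may depend on anything except the generation and the square under consideration.

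\medskip
\noindent{\it A tree of squares.}
Let $R$ be a half open dyadic square with $\nu(R)>0$, and consider its dyadic subsquares $Q$ of side $\delta\ell(R)$. Those with $\nu(Q)<\delta^2\nu(R)/2$ carry at most half of $\nu(R)$. Split the others into at most $Cs$ classes, according to the dyadic size of $\nu(Q)$ and to their grid position modulo $64$. Let $\cS(R)$ be a class of largest mass, and $N(R)$ its cardinality. Then
$$\nu(Q)\geq\frac{\nu(R)}{Cs\,N(R)}\qquad\mbox{for }Q\in\cS(R).$$
Starting from $R_0$, this defines a tree. Along any branch $R_0\supset R_1\supset\dots\supset R_j$,
\begin{equation}\label{branch}
\prod_{i<j}N(R_i)\geq\frac{(Cs)^{-j}}{\nu(R_j)}\gtrsim(Cs)^{-j}\,\delta^{-jd}.
\end{equation}
Let $z_R$ be the center of $R$, and put $B_R=B(z_R,10\ell(R))$. For $Q\in\cS(R)$, the discs $2B_Q$ are pairwise disjoint and lie in $B_R$. The limit set $F$ of the tree is a compact subset of $E$.

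\medskip
\noindent{\it The map.}
For each $R$ in the tree, apply Lemma \ref{block} with $\rho=20\delta$ to the points $(z_Q-z_R)/\ell(R)$, $Q\in\cS(R)$, and rescale. We get a $K$-quasiconformal map $\psi_R$ which is the identity outside $B_R$, is conformal on each $2B_Q$, and satisfies
\begin{equation}\label{sum}
\sum_{Q\in\cS(R)}|\psi_R'(z_Q)|^d\geq C^{-1}N(R)^{1-\eta}\,\delta^{-2\eta}.
\end{equation}
Let $\Psi_j$ be equal to $\psi_R$ on $B_R$ for each $R$ of generation $j$, and to the identity elsewhere. Set $\Phi_0={\rm id}$ and $\Phi_{j+1}=\Phi_j\circ\Psi_j$. As $\Psi_j$ maps each of these discs $B_R$ onto itself, induction shows that $\Phi_j$ is $K$-quasiconformal, and that it is conformal on $2B_R$ for all $R$ of generation $j$. A subsequence of $\{\Phi_j\}$ converges to a $K$-quasiconformal map $\phi$, and $\phi(B_R)=\Phi_j(B_R)$ for such $R$.

By Koebe's theorem, $|\Phi_j'|$ varies by at most an absolute factor on $B_R$, and $\diam\Phi_j(B_R)$ is comparable to $\delta^j|\Phi_j'(z_R)|$. By the chain rule, along any branch,
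\begin{equation}\label{Dj}
D_j:=\prod_{i<j}\delta\,|\psi_{R_i}'(z_{R_{i+1}})|\lesssim C^j\diam\phi(B_{R_j}).
\end{equation}

\medskip
\noindent{\it The measure.}
Let $\sigma$ be the probability measure on $F$ which distributes the mass of $\overline R$ among the squares $\overline Q$, $Q\in\cS(R)$, in proportion to $|\psi_R'(z_Q)|^d$. By \eqref{sum},
$$\frac{\sigma(\overline Q)}{\sigma(\overline R)}\leq C\,\bigl(\delta|\psi_R'(z_Q)|\bigr)^d\,\delta^{2\eta-d}\,N(R)^{\eta-1}.$$
We multiply along a branch and use \eqref{branch} and \eqref{Dj}:
$$\sigma(\overline{R_j})\lesssim(Cs)^jD_j^d\,\delta^{j(2\eta-d)+jd(1-\eta)}\lesssim(Cs)^j\,\delta^{j\eta(2-d)}\diam(\phi(B_{R_j}))^d.$$
Choose $s$ so large that $Cs\leq\delta^{-\eta(2-d)/2}$. Since $K\leq2$, \eqref{qs2} gives $\delta^j\lesssim\diam(\phi(B_{R_j}))^{1/2}$. Hence
$$\sigma(\overline{R_j})\lesssim\diam(\phi(B_{R_j}))^{t},\qquad t=d+\tfrac14\,\eta\,(2-d).$$
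Let $x\in F\cap\overline{R_j}$ and $\delta^{j+1}<r\leq\delta^j$. Then $B(x,r)\subset B_{R_j}$, so $B(x,r)\cap F\subset\overline{R_j}$. By \eqref{qs2}, $\sigma(B(x,r))\lesssim\diam(\phi(B(x,r)))^t$. Lemma \ref{mass} gives $\dim\phi(E)\geq t$. \qed

\section{Examples showing that the estimates are sharp}\label{sec4}

\subsection{Basic construction}

We start from $[0,1]^2$, and at each step we replace every square by some of its four dyadic children. A \emph{point step} keeps the lower left child, a \emph{line step} keeps the two lower children, and a \emph{square step} keeps all four. The steps are grouped in stages, and stage $i$ has $i$ steps:
\begin{itemize}
\item if $0<d\leq1$, it has $\lfloor di\rfloor$ line steps, followed by point steps;
\item if $1<d<2$, it has $\lfloor(2-d)i\rfloor$ line steps, followed by square steps.
\end{itemize}
Let $E_d$ be the limit set. After $n$ steps there are $2^{dn+o(n)}$ squares of side $2^{-n}$. Giving equal mass to all of them, we see that $\dim E_d=d$. Notice that $E_d\subset\R$ when $d\leq1$.

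\subsection{The images of $E_d$}

\begin{lemma}\label{example}
There is an absolute constant $C_1$ such that the following holds for every $K$-quasiconformal map $\phi$.
\begin{itemize}
\item[(a)] If $d<1$ and $\phi(\R)=\R$, then $\dim\phi(E_d)\leq d_K$.
\item[(b)] If $d\leq1$ and $K\leq2$, then $1/\dim\phi(E_d)\geq1/d_K-C_1k^2$.
\item[(c)] If $1<d<2$ and $K\leq2$, then $\dim\phi(E_d)\leq d+2C_1k^2(2-d)$.
\end{itemize}
\end{lemma}

\begin{proof}
For a square $Q$ with lower side $[x,y]$, put $\omega(Q)=|\phi(y)-\phi(x)|$. By \eqref{qs}, $\omega(Q)\approx\diam\phi(Q)\approx|\phi(Q)|^{1/2}$. Fix $0<t\leq2$. We estimate how the sum of $\omega(Q)^t$ over the current squares changes.

A line step multiplies the contribution of $Q$ by
$$H(w)=|w|^t+|1-w|^t,\qquad w=\frac{\phi(\frac{x+y}2)-\phi(x)}{\phi(y)-\phi(x)}.$$
In case (a) we have $0<w<1$. So, by concavity, $H(w)\leq2^{1-t}$ for $t\leq1$.

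For $K\leq2$ we use the flatness of quasiconformal images of lines, in the spirit of \cite{MV}. Consider the normalized maps with Beltrami coefficient $\zeta\mu_\phi/k$, $|\zeta|<1$. The corresponding ratio $w(\zeta)$ is holomorphic, $w(0)=1/2$, and $w(\zeta)$ is bounded for $|\zeta|\leq1/2$ by \eqref{qs}. As $k\leq1/3$, the Schwarz lemma gives $|w-1/2|\leq Ck$. Since $H(w)=H(1-w)$, the gradient of $H$ vanishes at $1/2$, and its second derivatives near $1/2$ are $O(t)$. Thus
\begin{equation}\label{line}
H(w)\leq2^{\,1-t+C_1k^2t}
\end{equation}
for small $k$. For the remaining $k\leq1/3$, \eqref{line} follows from the boundedness of $w$, after increasing $C_1$.

By \eqref{qs}, $b$ consecutive point steps multiply the contribution of $Q$ by at most $C(K)\,2^{-bt/K}$. After $b$ consecutive square steps, the descendants $Q'$ of $Q$ satisfy $\sum\omega(Q')^2\lesssim|\phi(Q)|\lesssim\omega(Q)^2$. By H\"older's inequality, these steps multiply the contribution of $Q$ by at most $C(K)\,2^{b(2-t)}$.

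The first $i$ stages have $n=i(i+1)/2$ steps, and the constants above contribute a factor $C(K)^i=2^{o(n)}$. So at the end of stage $i$ the sum is at most $2^{e(t)n+o(n)}$, where in the three cases, respectively,
\begin{align*}
e(t)&=d(1-t)-(1-d)t/K=d\,(1-t/d_K)\qquad(t\leq1),\\
e(t)&=d\,(1-t/d_K+C_1k^2t),\\
e(t)&=(2-d)(1-t+C_1k^2t)+(d-1)(2-t)=d-t+C_1k^2t\,(2-d).
\end{align*}
If $e(t)<0$, then $\H^t(\phi(E_d))=0$. The three statements follow.
\end{proof}

Part (a) completes the proof of Theorem \ref{main}.

\section{Proof of Theorems \ref{plane} and \ref{remov}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{plane}]
Let $d\leq1$. We have $\Delta(d,K)\geq d_K$, by Theorem \ref{main}(b) if $d<1$ and trivially if $d=1$. By Lemma \ref{example}(b), $t=\dim\phi(E_d)$ satisfies
$$t-d_K\leq C_1k^2\,t\,d_K\leq4C_1k^2d.$$
This proves the last assertion of the theorem. Moreover,
$$d_K-d=\frac{(K-1)\,d\,(1-d)}{1+(K-1)d}\approx k\,d\,(1-d).$$
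So we get the upper estimate in \eqref{order} for $d\leq1$, and the lower one for $d\leq1/2$. For $d>1$ the upper estimate is Lemma \ref{example}(c).

Finally, let $1/2\leq d<2$. Applying Proposition \ref{second} with an exponent slightly smaller than $d$, we see that every compact set of dimension $d$ has a $K$-quasiconformal image of dimension at least
\begin{equation}\label{quad}
d+c_2k^2(2-d),
\end{equation}
where $0<c_2\leq1$ is absolute. This gives the remaining part of the lower estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{remov}]
Write $K=K_1K_2$ with $K_1=\min(\sqrt K,2)$, and let $k_1=(K_1-1)/(K_1+1)$. Then $K_2k_1^2\approx(K-1)^2/K$. Suppose that $\dim E=d>0$ and
$$\frac1d-1<c_2K_2k_1^2.$$
By Theorem \ref{main}(b), or trivially if $d\geq1$, the set $E$ has a $K_2$-quasiconformal image whose dimension $d'$ satisfies $1/d'-1<c_2k_1^2$. In particular, $d'>1-c_2k_1^2\geq1/2$. If $d'\leq1$, by \eqref{quad} a further $K_1$-quasiconformal map raises the dimension above $1$. In any case $E$ has a $K$-quasiconformal image of dimension greater than $1$, so it is not $K$-removable. Hence $1/d(K)-1\geq c_2K_2k_1^2$.

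Conversely, if $K\geq2$, then $d(K)\geq2/(K+1)$ gives
$$\frac1{d(K)}-1\leq\frac{K-1}2\leq\frac{(K-1)^2}K.$$
If $K\leq2$ and $1/d-1>C_1Kk^2$, then by Lemma \ref{example}(b) all $K$-quasiconformal images of $E_d$ have dimension less than $1$. So $E_d$ is $K$-removable, and $1/d(K)-1\leq C_1Kk^2$.

For the last assertion, we have shown that $d(K)<1$ for all $K>1$. On the other hand, if $\dim E<1$, then $\dim E<2/(K+1)$ for some $K>1$.
\end{proof}

\section{Final remarks}\label{sec6}

We have only used Lemma \ref{mainlem} with $\tau<1$. Taking $\tau=K$, we get a quantitative form, in the plane, of Kovalev's theorem \cite{Kov} that sets of dimension less than $1$ have quasiconformal images of arbitrarily small dimension. Namely, every bounded set $E$ of dimension $0<d<1$ has a $K$-quasiconformal image such that
$$\frac1{\dim\phi(E)}-1\geq K\Bigl(\frac1d-1\Bigr).$$
Indeed, let $1>s_j\downarrow d$, and cover $E$ by discs $B(x_{ij},r_{ij})$ with $x_{ij}\in E$ and $\sum_ir_{ij}^{s_j}\leq2^{-j}$. Apply the lemma to $\nu=\sum_{i,j}r_{ij}^{s_j}\delta_{x_{ij}}$. Then $\diam\phi(B(x_{ij},r_{ij}))\lesssim r_{ij}^{s_j/s_j'}$, where $1/s_j'-1=K(1/s_j-1)$, and the claim follows. We do not assert that this bound is optimal.

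Letting $r\to0$ in \eqref{size} shows that the Jacobian of $\phi$ is comparable almost everywhere to
$$\Bigl(\sup_{\rho>0}\frac{\nu(B(x,\rho))}\rho\Bigr)^{2(1-\tau)}.$$
Thus every real power less than $2$ of this maximal function is comparable to a quasiconformal Jacobian. Related results for Riesz potentials were obtained in \cite{KM} by means of convex functions.

By Theorem \ref{remov}, for small $k$ the number $(1-d(K))/k^2$ lies between two positive absolute constants. We do not know whether it has a limit as $K\to1$, nor whether $K\,d(K)\to2$ as $K\to\infty$.

\begin{thebibliography}{ACMOU}

\bibitem[AH]{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function spaces and potential theory}, Springer, Berlin, 1996.

\bibitem[Ast]{Ast} K. Astala, Area distortion of quasiconformal mappings, \emph{Acta Math.} 173 (1994), 37--60.

\bibitem[ACMOU]{ACMOU} K. Astala, A. Clop, J. Mateu, J. Orobitg, and I. Uriarte-Tuero, Distortion of Hausdorff measures and improved Painlev\'e removability for quasiregular mappings, \emph{Duke Math. J.} 141 (2008), 539--571.

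\bibitem[ACTUV]{ACTUV} K. Astala, A. Clop, X. Tolsa, I. Uriarte-Tuero, and J. Verdera, Quasiconformal distortion of Riesz capacities and Hausdorff measures in the plane, \emph{Amer. J. Math.} 135 (2013), 17--52.

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[BP]{BP} J. Becker and Ch. Pommerenke, On the Hausdorff dimension of quasicircles, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 12 (1987), 329--333.

\bibitem[BS]{BS} D. Beliaev and S. Smirnov, Random conformal snowflakes, \emph{Ann. of Math.} 172 (2010), 597--615.

\bibitem[Bis]{Bis} C.~J. Bishop, Quasiconformal mappings which increase dimension, \emph{Ann. Acad. Sci. Fenn. Math.} 24 (1999), 397--407.

\bibitem[Jer]{Jer} R.~L. Jerrard, Lower bounds for generalized Ginzburg--Landau functionals, \emph{SIAM J. Math. Anal.} 30 (1999), 721--746.

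\bibitem[Kov]{Kov} L.~V. Kovalev, Conformal dimension does not assume values between zero and one, \emph{Duke Math. J.} 134 (2006), 1--13.

\bibitem[KM]{KM} L.~V. Kovalev and D. Maldonado, Mappings with convex potentials and the quasiconformal Jacobian problem, \emph{Illinois J. Math.} 49 (2005), 1039--1060.

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[MV]{MV} P. Mattila and M. Vuorinen, Linear approximation property, Minkowski dimension, and quasiconformal spheres, \emph{J. London Math. Soc.} 42 (1990), 249--266.

\bibitem[PS]{PS} I. Prause and S. Smirnov, Quasisymmetric distortion spectrum, \emph{Bull. Lond. Math. Soc.} 43 (2011), 267--277.

\bibitem[San]{San} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} 152 (1998), 379--403.

\bibitem[Smi]{Smi} S. Smirnov, Dimension of quasicircles, \emph{Acta Math.} 205 (2010), 189--197.

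\bibitem[TU]{TU} X. Tolsa and I. Uriarte-Tuero, Quasiconformal maps, analytic capacity, and non linear potentials, \emph{Duke Math. J.} 162 (2013), 1503--1566.

\bibitem[Tys]{Tys} J.~T. Tyson, Quasiconformal and Sobolev distortion of dimension, arXiv:2603.11217.

\end{thebibliography}

\end{document}
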